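\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\epsilon}
\newcommand{\iu}{\mathrm i}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Oh}{\mathcal O}
\newcommand{\Sob}{\mathrm H}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\dotp}[2]{\langle #1,#2\rangle}
\newcommand{\ddotp}[2]{\langle\!\langle #1,#2\rangle\!\rangle}
\newcommand{\uap}{u_{\mathrm{ap}}}

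\title{NLS Solitary Waves that Oscillate Forever\\ in a Confining Potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct solitary waves of focusing nonlinear Schr\"odinger equations that move for all time in a slowly varying, anharmonic, confining potential $W(\eps x)$.

Given a family of nondegenerate periodic orbits of Newton's equation, we show that, for every small $\eps$ and for most orbits and masses, there is an exact solution, periodic in time up to a phase, which stays $O(\eps^2)$-close to the soliton manifold and follows the orbit forever.

In dimensions one and two the potential need only be smooth, with polynomial growth and controlled derivatives. In higher dimensions we treat axially symmetric potentials and potentials that are harmonic outside a ball. Nothing is assumed about internal modes or threshold resonances of the solitary wave.
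\end{abstract}

\section{Introduction}

This paper concerns the equation
\begin{equation}\label{NLS}
\iu\partial_t\psi=-\Delta\psi+V(x)\psi-f(\psi),\qquad V(x)=W(\eps x),\quad x\in\R^d,
\end{equation}
where $W$ is confining, $\eps>0$ is small and $f(\psi)=g(|\psi|^2)\psi$. Let $\eta_\mu$ be a positive radial solution of
\begin{equation}\label{profile}
-\Delta\eta+\mu\eta-f(\eta)=0,
\end{equation}
and let
\[
(\cS_{ap\gamma}u)(x):=e^{\iu p\cdot(x-a)+\iu\gamma}u(x-a).
\]
The functions $\cS_{ap\gamma}\eta_\mu$ form the \emph{soliton manifold}, which is invariant when $V$ is constant.

Jonsson, Fr\"ohlich, Gustafson and Sigal \cite{JFGS} proved that a solution starting near this manifold stays near it for a long time, and that its position and momentum approximately obey Newton's equations
\begin{equation}\label{Newton}
\dot a=2p,\qquad \dot p=-\nabla V(a).
\end{equation}
Their time interval has length of order $\eps^{-1}$ for orbits whose energy is of order one, which is a bounded number of oscillations. It grows to $\eps^{-3/2}$ near the bottom of the well. They also exhibited, for quadratic $V$, exact solutions that follow \eqref{Newton} for all time, and they took this as evidence that an accelerated solitary wave in a confining potential can live indefinitely.

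The quadratic case is exceptional, because the potential seen from the accelerated frame does not depend on time. In an anharmonic trap the wave is squeezed and released during each oscillation. This drives the radiation field, and the radiation cannot escape: it comes back and hits the wave again and again. The question is whether a moving solitary wave can nevertheless survive forever.

We show that it can. Let $q_\omega(\omega t)$ be a family of nondegenerate periodic solutions of $\ddot q=-2\nabla W(q)$, labeled by the frequency $\omega$. Roughly stated, our theorem says that for all $(\omega,\mu)$ outside a set whose measure tends to zero with $\eps$, Eq.~\eqref{NLS} has a solution
\[
\psi(t)=\cS_{a(t)p(t)\gamma(t)}\big(\eta_\mu+O(\eps^2)\big),\qquad
a(t)=\eps^{-1}q_\omega(\eps\omega t)+O(\eps),
\]
with errors that are \emph{uniform in $t\in\R$}. The orbits may be large and may be unstable, and $W$ need not be close to a quadratic function. In one dimension, where typical orbits are periodic, it follows that most points of the soliton manifold are shadowed for all time by true solutions (Corollary~\ref{cor}).

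We look for $\psi$ in the form $e^{\iu\lambda t}u(\eps\omega t,x)$, with $u$ periodic in its first argument. We solve the equation for $u$ to high order in $\eps$ and then correct it by a Nash--Moser iteration. The linearized operator has small divisors $\eps\omega k+\lambda+E_j$, where $k\in\mathbb Z$ and the $E_j$ are the eigenvalues of $-\Delta+V$. There are two main difficulties.

First, the solitary wave contributes a time-dependent potential of order one to this operator, so the problem is not perturbative. We show that, apart from the two symmetry modes, an approximate null vector has almost none of its mass near the solitary wave. As a result, all small eigenvalues increase with $\mu$, and they can be kept away from zero.

Second, the $E_j$ have no known gaps or clusters; in two dimensions their mean spacing tends to zero. We use instead the fact that a fast wave spends little time near the solitary wave. After averaging over both $\omega$ and $\mu$, this shows that most high time-frequencies $k$ are weakly coupled to their neighbors. Long runs of such frequencies act as barriers to the transfer of energy, and one barrier in each dyadic block is enough for a tame estimate.

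Newton's law for solitary waves on finite time intervals goes back to Bronski and Jerrard \cite{BJ} and to Fr\"ohlich, Tsai and Yau \cite{FTY}; see also \cite{Ke,FGJS,JFGS} and, recently, \cite{AC}. Holmer and Zworski \cite{HZ} reached the time $\eps^{-1}\log(1/\eps)$ for the cubic equation on the line. For slow waves in a small decaying potential on $\R^3$, Bambusi and Maspero \cite{BM} controlled the mechanical energy for all polynomial times, using dispersion. Benci, Ghimenti and Micheletti \cite{BGM} work in a different scaling, in which the binding energy dominates the mechanical energy.

Results for all times on trapped waves mostly concern waves at or near rest. Floer and Weinstein \cite{FW} attached a standing wave to each nondegenerate critical point of $W$, and our theorem is an analogue of theirs for periodic orbits. Gang and Sigal \cite{GS} proved relaxation to a minimum of a non-confining potential. Pelinovsky and Kevrekidis \cite{PK} found periodic motions near small dark solitons in a slightly perturbed parabolic trap. Apart from motions generated by a symmetry, such as rigid rotation in a radial trap, we know of no earlier construction of a solitary wave of \eqref{NLS} that follows a non-constant bounded orbit forever. The closest result in spirit is the desingularization of periodic point vortex motion for the Euler equations by Hassainia, Hmidi and Roulley \cite{HHR}.

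Our iteration belongs to the approach of Craig and Wayne \cite{CW} and Bourgain \cite{Bo}. The use of a sublinear bound on the number of resonant sites is Bourgain's. Eigenvalue variation, combined with tame estimates that lose a fraction of the derivatives, is used as in Berti and Bolle \cite{BB}. The averaging in Section~\ref{sec:barrier} is related to the spectral averaging of localization theory \cite{SW}.

Section~\ref{sec:main} contains the hypotheses and the theorem. Section~\ref{sec:lin} treats the linearization at a free solitary wave, and Section~\ref{sec:app} constructs approximate solutions. The first difficulty above is resolved in Sections~\ref{sec:deloc} and~\ref{sec:L2}, and the second in Sections~\ref{sec:barrier} and~\ref{sec:tame}. Section~\ref{sec:proof} completes the proof. Two appendices contain the basic inequalities.

\section{Notation, assumptions and main result}\label{sec:main}

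Let $\T=\R/2\pi\mathbb Z$, with normalized measure, and $\jp x^2=1+|x|^2$. We write $\|\cdot\|$ for the $L^2$ norm on $\R^d$ or on $\T\times\R^d$, and for the corresponding operator norms. We set $\dotp uv=\operatorname{Re}\int u\bar v\,dx$ and $\ddotp uv=\int_\T\dotp uv\,d\theta$. Sobolev spaces are denoted by $\Sob^s$, and $B_R=\{|x|<R\}$. Derivatives of nonlinear maps are real-linear. Finally,
\[
H:=-\Delta+V,\qquad \|w\|_{\mathcal H}^2:=\|\nabla w\|^2+\|V^{1/2}w\|^2 .
\]

\paragraph{Assumptions on the external potential.}
The function $W$ is smooth, $W\ge1$ (which can be arranged by adding a constant), and for some $0<r_0\le r$,
\begin{equation}\label{W}
C^{-1}\jp x^{r_0}\le W(x)\le C\jp x^r,\qquad |\partial^\alpha W|\le C_\alpha W\quad\text{for all }\alpha .
\end{equation}
In addition, one of the following holds.
\begin{itemize}
\item[(A)] $d=1$ or $d=2$.
\item[(B)] $d\ge3$ and $W=c+\sum_j\varpi_j^2x_j^2+W_1$, where $W_1\in C_c^\infty$ is arbitrary and the numbers $\varpi_j>0$ have rational ratios.
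\item[(C)] $d\ge3$ and $W$ is invariant under the group $\mathrm O(d-1)$ acting on $x'=(x_2,\dots,x_d)$.
\end{itemize}
In case (C), the orbits below lie on the $x_1$-axis, $\cJ_\omega$ acts only on variations along this axis, and from Section~\ref{sec:app} on we work with $\mathrm O(d-1)$-invariant functions.

\paragraph{Assumptions on the classical orbits.}
Let $\Omega\subset(0,\infty)$ be a compact interval of positive length. Let $q_\omega:\T\to\R^d$, $\omega\in\Omega$, be a smooth family of non-constant solutions of
\begin{equation}\label{orbit}
\tfrac12\omega^2q''+\nabla W(q)=0,
\end{equation}
and put $p_\omega=\frac12\omega q_\omega'$. Then $(\eps^{-1}q_\omega,p_\omega)(\eps\omega t)$ solves \eqref{Newton}. We assume that, on $2\pi$-periodic functions,
\begin{equation}\label{nondeg}
\ker\cJ_\omega=\R q_\omega',\qquad\text{where }\cJ_\omega:=\tfrac12\omega^2\partial_\theta^2+W''(q_\omega).
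\end{equation}
A single orbit satisfying \eqref{nondeg} generates such a family, by the implicit function theorem. For $d=1$, condition \eqref{nondeg} says that the derivative of the period with respect to the energy is not zero. For instance, it holds for every non-constant orbit of $W=1+x^4$.

\paragraph{Assumptions on the nonlinearity.}
We take $f(\psi)=g(|\psi|^2)\psi$, with $g\in C^\infty([0,\infty),\R)$ and $g(0)=0$. For $\mu$ in a compact interval $I\subset(0,\infty)$ of positive length, we assume the usual conditions for orbital stability:
\begin{enumerate}
\item Eq.~\eqref{profile} has a positive radial solution $\eta=\eta_\mu$, which is a smooth function of $\mu$ with values in the Schwartz space;
\item $\partial_\mu\|\eta_\mu\|^2>0$;
\item the operator $-\Delta+\mu-g(\eta^2)-2g'(\eta^2)\eta^2$ has exactly one negative eigenvalue, and its kernel is spanned by $\partial_1\eta,\dots,\partial_d\eta$.
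\end{enumerate}
Examples are $f=|\psi|^2\psi$ for $d=1$, and $f=|\psi|^2\psi-|\psi|^4\psi$ for $d\ge2$ and $\mu$ slightly below $3/16$; see \cite{LRN}.

We write $\xi=(\omega,\mu)\in\Xi:=\Omega\times I$.

\begin{theorem}\label{thm}
Under the assumptions above, there are $\eps_0,C>0$ and measurable sets $\Xi_\eps\subset\Xi$, $0<\eps<\eps_0$, with
\[
\lim_{\eps\to0}|\Xi\setminus\Xi_\eps|=0,
\]
such that the following holds. For every $(\omega,\mu)\in\Xi_\eps$, Eq.~\eqref{NLS} has a solution $\psi\in C^1(\R,D(H)\cap L^\infty)$ with
\[
\psi(t+T)=e^{\iu\lambda T}\psi(t),\qquad T=\frac{2\pi}{\eps\omega},
\]
for some $\lambda\in\R$. For all $t\in\R$,
\begin{gather}
\psi(t)=\cS_{a(t)p(t)\gamma(t)}\big(\eta_\mu+w(t)\big),\qquad \|w(t)\|_{\mathcal H}\le C\eps^2,\label{T1}\\
|a(t)-\eps^{-1}q_\omega(\eps\omega t)|\le C\eps,\qquad |p(t)-p_\omega(\eps\omega t)|\le C\eps^2,\label{T2}
\end{gather}
and, uniformly in $t$,
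\begin{equation}\label{T3}
\dot a=2p,\qquad \dot p=-\nabla V(a)+O(\eps^3),\qquad \dot\gamma=\mu+|p|^2-V(a)+O(\eps^2).
\end{equation}
\end{theorem}

No small value of $\eps$ is excluded. Every point of $\Xi$ is a limit of points of $\Xi_\eps$ as $\eps\to0$, so \emph{every} orbit of the family is a limit of rescaled trajectories of such solutions.

\begin{corollary}\label{cor}
Let $d=1$, and let $\mathcal A\subset\R^2$ be the annulus filled by the curves $(q_\omega,p_\omega)$, $\omega\in\Omega$. For all $(q_0,p_0,\mu)\in\mathcal A\times I$ outside a set of measure $o(1)$, there is a solution of \eqref{NLS} with
\[
\sup_{t\in\R}\ \inf_\gamma\|\psi(t)-\cS_{a(t)p(t)\gamma}\eta_\mu\|_{\Sob^1}\le C\eps,
\]
where $(a,p)$ is the exact solution of \eqref{Newton} with initial value $(q_0/\eps,p_0)$.
\end{corollary}

\begin{remark}
The theorem constructs particular solutions; we do not claim that they are stable. It does not cover quasi-periodic orbits, nonlocal or non-smooth nonlinearities, or general traps in dimension $d\ge3$. The alternatives (A)--(C) are needed only in Lemma~\ref{lem:few}.
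\end{remark}

\paragraph{Function spaces.}
Fix an integer $m\ge d+1+2d/r_0$. Let $\cB=D(H^m)$, with norm $\|H^m\cdot\|$, and let $\chi=\jp x^{-d}$. For $u=\sum_k\hat u_k(x)e^{\iu k\theta}$ set
\[
\|u\|_{s,j}^2=\sum_k\jp k^{2s}\|H^j\hat u_k\|^2,\qquad \|u\|_s=\|u\|_{s,m},
\]
and let $X^s$ be the space with norm $\|\cdot\|_s$. The projection onto the modes $|k|\le N$ is $\Pi_N$. The product and composition estimates in these spaces, which are uniform in $\eps$, are listed in Appendix~\ref{app:spaces} and will be used freely. Constants $C$ never depend on $\eps$ or $N$, and $\eps$ is always assumed small enough.

\section{Linearization around a solitary wave}\label{sec:lin}

In this section $\mu$ is fixed and the space variable is $y$. We prove two lemmas on the operator $\cL:=-\Delta+\mu-f'(\eta)$. It satisfies
\begin{equation}\label{zero}
\cL(\iu\eta)=0,\quad \cL\nabla\eta=0,\quad \cL\partial_\mu\eta=-\eta,\quad \cL(\iu y\eta)=-2\iu\nabla\eta,
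\end{equation}
and its kernel is spanned by $\iu\eta$ and the $\partial_j\eta$. The tangent space to the soliton manifold is
$\cZ=\operatorname{span}_\R\{\iu\eta,\partial_j\eta,\partial_\mu\eta,\iu y_j\eta\}$.
Under our assumptions the form $\dotp{\cdot}{\iu\,\cdot}$ is nondegenerate on $\cZ$, and
\begin{equation}\label{coercive}
\dotp{\cL v}v\ge c\|v\|_{\Sob^1}^2\quad\text{if }\dotp v{\iu z}=0\text{ for all }z\in\cZ,
\end{equation}
with $c>0$; see \cite{We} and \cite[Proposition D.1]{FGJS}.

Whenever we expand a real-linear equation in a Fourier series, we first complexify it by replacing $v$ with $(v,\bar v)$. Real-linear symmetric operators become Hermitian operators on $L^2(\R^d,\mathbb C^2)$, whose inner product we denote by $(\cdot,\cdot)$. Multiplication by $\iu$ becomes $\iu\Sigma$, where $\Sigma=\operatorname{diag}(1,-1)$, and
\begin{equation}\label{fprime}
f'(u)=\begin{pmatrix}g+g'|u|^2&g'u^2\\ g'\bar u^2&g+g'|u|^2\end{pmatrix},
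\end{equation}
with $g$ and $g'$ evaluated at $|u|^2$.

An \emph{internal mode} of frequency $\nu\in\R\setminus\{0\}$ is a nonzero $\phi\in\Sob^2$ with $(\cL+\nu\Sigma)\phi=0$. Embedded and threshold eigenvalues are allowed. By \eqref{zero}, such a mode satisfies $(\phi,\Sigma z)=0$, first for $z\in\ker\cL$ and then for all $z\in\cZ$. Hence \eqref{coercive} gives
\begin{equation}\label{Krein}
-\nu(\Sigma\phi,\phi)=(\cL\phi,\phi)\ge c\|\phi\|_{\Sob^1}^2 .
\end{equation}
Modes of different frequencies are orthogonal for $(\cL\cdot,\cdot)$, so by \eqref{coercive} there are at most countably many frequencies. Let $\phi_1,\phi_2,\dots$ be a finite or infinite list consisting of a basis of $\cZ$, followed by internal modes that span a dense subspace of each eigenspace.

\begin{lemma}\label{lem:local}
For every $\delta>0$ there is $n$ such that, for all $\nu\in\R$ and $v\in\Sob^2$,
\[
\|\jp y^{-1}v\|\le\delta\|v\|+n\Big(\|(\cL+\nu\Sigma)v\|_{L^2(B_n)}+\sum_{j\le n}|(v,\Sigma\phi_j)|\Big).
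\]
\end{lemma}

\begin{proof}
Otherwise there are $\nu_n$ and $v_n$ with $\|v_n\|=1$ and $\|\jp y^{-1}v_n\|>\delta$, for which the expression in parentheses is less than $1/n$.

Suppose that $|\nu_n|\to\infty$ along a subsequence. Apply \eqref{shell} to each component of $v_n$, with $e=-\mu\mp\nu_n$ and $R$ fixed. This gives $\delta\le CR^{-1/3}$ for every $R$, which is false.

So we may assume that $\nu_n\to\nu$ and $v_n\rightharpoonup v$ in $L^2$. By interior elliptic estimates the convergence is strong on balls, and therefore $v\ne0$. Moreover $(\cL+\nu\Sigma)v=0$ and $(v,\Sigma\phi_j)=0$ for all $j$. If $\nu\neq0$, this contradicts \eqref{Krein}. If $\nu=0$, it contradicts the nondegeneracy of the symplectic form on $\cZ$.
\end{proof}

Fix $\vartheta\in C_c^\infty(B_2)$ with $0\le\vartheta\le1$ and $\vartheta=1$ on $B_1$.

\begin{lemma}\label{lem:cut}
Let $\phi$ be an internal mode of frequency $\nu$, and let $\phi^\eps=\vartheta(\sqrt\eps\,y)\phi$. Then, as $\eps\to0$,
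\[
\|(\cL+\nu\Sigma)\phi^\eps\|+\eps^2\|\jp y^2\phi^\eps\|=o(\eps).
\]
\end{lemma}

\begin{proof}
The second term is $o(\eps)$ by dominated convergence. With $R=\eps^{-1/2}$, the first is at most
\[
CR^{-2}\|\phi\|_{L^2(|y|\ge R)}+CR^{-1}\|\nabla\phi\|_{L^2(|y|\ge R)} .
\]
It is therefore enough to show that $\|\nabla\phi\|_{L^2(|y|\ge R)}=o(1/R)$.

By elliptic regularity $\phi$ lies in every $\Sob^s$. Hence each component $\phi_\pm$ solves $(-\Delta-e)\phi_\pm=h$, with $e\in\R$ and $h$ a Schwartz function. If $e>0$, then $\phi_\pm\in L^2$ forces the Fourier transform of $h$ to vanish on the sphere of radius $\sqrt e$, so $\phi_\pm$ is a Schwartz function. If $e\le0$, we test the equation against $(1-\vartheta(2y/R))^2\phi_\pm$ and get
\[
\|\nabla\phi_\pm\|^2_{L^2(|y|\ge R)}\le CR^{-2}\|\phi\|^2_{L^2(|y|\ge R/2)}+C\|h\|_{L^2(|y|\ge R/2)}\|\phi\|=o(R^{-2}).\qedhere
\]
\end{proof}

\section{Approximate periodic solutions}\label{sec:app}

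In this section we solve the periodic problem to any order in $\eps$. The function $e^{\iu\lambda t}u(\eps\omega t,x)$ solves \eqref{NLS} if and only if
\[
F(u):=-\iu\eps\omega\partial_\theta u+(H+\lambda)u-f(u)=0 .
\]
Gauge and time-translation invariance give, for every sufficiently regular periodic $u$,
\begin{gather}
\ddotp{F(u)}{\iu u}=\ddotp{F(u)}{\partial_\theta u}=0,\label{Noether}\\
F'(u)\iu u=\iu F(u),\qquad F'(u)\partial_\theta u=\partial_\theta F(u).\label{symm}
\end{gather}

We pass to a moving frame. Given $q:\T\to\R^d$ and $\Lambda:\T\to\R$, define $p$, the number $\lambda$ and the periodic function $\Gamma$ by
\begin{equation}\label{frame}
p=\tfrac12\omega q',\qquad \lambda+\omega\Gamma'=\mu+\Lambda+|p|^2-W(q),\qquad \int_\T\Gamma=0,
\end{equation}
and put $\cS=\cS_{q/\eps,\,p,\,\Gamma/\eps}$. For $\Psi=\Psi(\theta,y)$, direct computation gives
\begin{gather}
\cF:=\cS^{-1}F(\cS\Psi)=-\iu\eps\omega\partial_\theta\Psi+(-\Delta+\mu+\cR)\Psi-f(\Psi),\label{cF}\\
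\cR:=\Lambda+\tfrac12\eps\omega^2q''\cdot y+W(q+\eps y)-W(q).\nonumber
\end{gather}
In this frame the two symmetry directions are $Z_1:=\iu\Psi$ and
\[
Z_2:=\eps\cS^{-1}\partial_\theta(\cS\Psi)=-q'\cdot\nabla\Psi+\iu(\Gamma'-p\cdot q'+\eps p'\cdot y)\Psi+\eps\partial_\theta\Psi .
\]
We write $\Oh(\eps^n)$ for $\eps^n$ times a smooth function of $(\theta,\xi,\eps)\in\T\times\Xi\times[0,1]$ with values in $\R$, $\R^d$ or the Schwartz space.

\begin{proposition}\label{prop:app}
For every $M\ge3$ there are
\begin{equation}\label{ansatz}
q=q_\omega+\Oh(\eps^2),\qquad \Lambda=\Oh(\eps^2),\qquad \Psi=\eta_\mu+\Oh(\eps^2)
\end{equation}
for which $\cF=\Oh(\eps^M)$.
\end{proposition}

\begin{proof}
We begin with two consequences of \eqref{ansatz}. By \eqref{orbit}, multiplication by $\cR$ gains a factor $\eps^2$ on Schwartz functions. Also, $\omega(\Gamma'-p\cdot q')=\mu-\lambda+\Lambda-|p|^2-W(q)$, and the classical energy is conserved. Hence
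\begin{equation}\label{Z}
Z_1=\iu\eta+\Oh(\eps),\qquad Z_2=-q_\omega'\cdot\nabla\eta+c_\omega\iu\eta+\Oh(\eps),
\end{equation}
where $c_\omega$ does not depend on $\theta$.

Next, if $\rho$ is a Schwartz function orthogonal to $\ker\cL$, then $\cL v=\rho$ has a unique solution $v=\cL^{-1}\rho$ orthogonal to $\ker\cL$. The identity $v=(-\Delta+\mu)^{-1}(\rho+f'(\eta)v)$ shows that $v$ is a Schwartz function that depends smoothly on parameters.

For $(q,\Lambda,\Psi)=(q_\omega,0,\eta)$ we have $\cF=\eps^2\rho+\Oh(\eps^3)$, with $\rho=\frac12(y\cdot W''(q_\omega)y)\eta$. This $\rho$ is real and even, hence orthogonal to $\ker\cL$. The choice $\Psi=\eta-\eps^2\cL^{-1}\rho$ settles the case $M=3$.

Now suppose that $\cF=\eps^n\rho+\Oh(\eps^{n+1})$, with $n\ge3$ and $\rho$ independent of $\eps$. By \eqref{Noether} and \eqref{Z},
\begin{equation}\label{solv}
\int_\T\dotp\rho{\iu\eta}\,d\theta=0,\qquad \int_\T q_\omega'\cdot\dotp\rho{\nabla\eta}\,d\theta=0 .
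\end{equation}
Add to $q$, $\Lambda$ and $\Psi$, respectively, the terms
\[
\eps^{n-1}q_1(\theta),\qquad \eps^{n-1}\mu_1(\theta),\qquad \eps^{n-1}\mu_1(\theta)\partial_\mu\eta+\eps^n\Psi_1(\theta,y).
\]
The change of $\cF$ at order $\eps^{n-1}$ is $\mu_1(\cL\partial_\mu\eta+\eta)=0$. Quadratic terms are $\Oh(\eps^{2n-2})$, and $2n-2\ge n+1$. The new coefficient of $\eps^n$ is therefore
\[
\rho-\iu\omega\mu_1'\partial_\mu\eta+(\cJ_\omega q_1)\cdot y\eta+\cL\Psi_1 .
\]
By \eqref{solv} and \eqref{nondeg}, the equations
\[
\omega\dotp{\partial_\mu\eta}\eta\,\mu_1'=\dotp\rho{\iu\eta},\qquad
\tfrac12\|\eta\|^2\cJ_\omega q_1=\dotp\rho{\nabla\eta}
\]
have unique periodic solutions with $\int\mu_1=0$ and $\int q_1\cdot q_\omega'=0$. With this choice the sum of the first three terms is orthogonal to $\ker\cL$ for each $\theta$, and we choose $\Psi_1$ to cancel it. Then $\cF=\Oh(\eps^{n+1})$. In case (C), every step preserves the symmetry.
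\end{proof}

The integer $M\ge5$ will be fixed in Section~\ref{sec:proof}. From now on $q,\Psi,\lambda$ and $\cS$ are given by the proposition, and
\[
\uap:=\cS\Psi,\qquad u_0:=\Pi_{\eps^{-2}}\uap .
\]
The $\mu$-derivatives of $q$ and $\Gamma$ are $\Oh(\eps^2)$. Therefore
\begin{equation}\label{apbounds}
\partial_\mu\lambda=1+O(\eps^2),\qquad |\partial_\xi^\alpha\lambda|\le C,\qquad
\sup_\theta\|H^l\partial_\theta^s\partial_\omega^i\partial_\mu^j\uap\|\le C\eps^{-s-i},
\end{equation}
with constants depending on the indices. It follows that $u_0-\uap$ and its $\xi$-derivatives are smaller than any power of $\eps$ in every norm $\|\cdot\|_{s,l}$. In particular $u_0$ obeys the same bounds as $\uap$, and
\begin{equation}\label{res0}
\|F(u_0)\|_1\le C\eps^{M-1}.
\end{equation}

To remove the degeneracy \eqref{symm}, we set
\[
z_1=\iu u_0,\qquad z_2=\eps\partial_\theta u_0,\qquad Pv=\sum_{j=1,2}\ddotp v{z_j}z_j .
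\]
By \eqref{Z}, the Gram matrix of $z_1,z_2$ and its inverse are uniformly bounded. We shall solve
\[
\Phi(u):=F(u)+P(u-u_0)=0,
\]
and check at the end that the added term vanishes. The linearized operator is
\[
L(u):=\Phi'(u)=-\iu\eps\omega\partial_\theta+H+\lambda+U(u)+P,\qquad U(u):=-f'(u).
\]

\section{Delocalization of approximate null vectors}\label{sec:deloc}

In this section we show that, for most parameters, approximate null vectors of $L(u_0)$ hardly feel the $\mu$-dependence of the solitary wave. Let $\cG$ be the set of $\xi\in\Xi$ such that, for every trigonometric polynomial $v$ with values in $D(H)$,
\begin{equation}\label{G}
\|v\|=1,\quad \|L(u_0)v\|<\eps^3\qquad\Longrightarrow\qquad
\big|\ddotp{\partial_\mu[U(u_0)]v}v\big|\le\tfrac14 .
\end{equation}
The complement of $\cG$ is open in $\Xi$.

\begin{proposition}\label{prop:G}
$|\Xi\setminus\cG|\to0$ as $\eps\to0$.
\end{proposition}

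\begin{proof}
By Fubini's theorem and dominated convergence, we may fix $\mu$ and estimate the measure of the set of bad $\omega$. All bounds below are uniform in $\omega$ and $v$.

Let $v$ satisfy the hypothesis of \eqref{G}. Pair $L(u_0)v$ with $z_1$ and $z_2$, and use \eqref{symm} and \eqref{res0}. This gives
\begin{equation}\label{vz}
\ddotp v{z_j}=O(\eps^3),\qquad j=1,2.
\end{equation}
Hence $w=\cS^{-1}v$ satisfies $\|w\|=1$, $\ddotp w{Z_j}=O(\eps^3)$ and $\|\tilde Lw\|\le C\eps^3$, where
\[
\tilde L:=\cS^{-1}F'(\uap)\cS=-\iu\eps\omega\partial_\theta+\cL+B,\qquad B:=\cR+f'(\eta)-f'(\Psi).
\]
The operator $B$ is a symmetric multiplication operator, and
\begin{equation}\label{B}
|B|\le C\eps^2\jp y^2\jp{\eps y}^r .
\end{equation}

\emph{Step 1: components along the soliton manifold.}
For a Schwartz-valued test function $\phi=\Oh(1)$ we have, in $L^2(\T)$,
\begin{equation}\label{test}
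\eps\omega\,\partial_\theta\dotp w{\iu\phi}=\dotp{\tilde Lw}\phi-\dotp w{\tilde L\phi}=-\dotp w{\tilde L\phi}+O(\eps^3).
\end{equation}
We use four test functions. By \eqref{zero} and \eqref{cF},
\begin{align*}
\tilde L(\iu\Psi)&=\iu\cF=\Oh(\eps^M),\\
\tilde L\partial_\mu\eta&=-\Psi+\Oh(\eps^2),\\
\tilde L\nabla\Psi&=\nabla\cF-(\nabla\cR)\Psi=-\eps^2W''(q_\omega)y\eta+\Oh(\eps^3),\\
\tilde L(\iu y\eta)&=-2\iu\nabla\Psi+\Oh(\eps^2).
\end{align*}
Put $\mathsf m=\dotp w\Psi$, $\mathsf g=\dotp w{\iu\partial_\mu\eta}$, $\mathsf p=\dotp w{\iu\nabla\Psi}$ and $\mathsf a=\dotp w{y\eta}$. These functions are bounded in $L^2(\T)$, and \eqref{test} gives, in that space,
\begin{align*}
\mathsf m'&=O(\eps^2),&\eps\omega\mathsf g'&=\mathsf m+O(\eps^2),\\
\omega\mathsf p'&=\eps W''(q_\omega)\mathsf a+O(\eps^2),&\eps\omega\mathsf a'&=-2\mathsf p+O(\eps^2).
\end{align*}
The second equation shows that the mean of $\mathsf m$ is $O(\eps^2)$. The first then gives $\mathsf m=O(\eps^2)$, so $\mathsf g$ is a bounded constant plus $O(\eps)$. The last two equations give $\cJ_\omega\mathsf a=O(\eps)$ in $\Sob^{-1}(\T)$. By \eqref{nondeg}, $\mathsf a$ is a bounded multiple of $q_\omega'$ plus $O(\eps)$ in $\Sob^1(\T)$, and hence $\mathsf p=O(\eps)$.

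In view of \eqref{Z}, there are therefore bounded numbers $t_1,t_2$ such that $w^\sharp:=w-t_1Z_1-t_2Z_2$ satisfies
\begin{equation}\label{sharp}
\|\dotp{w^\sharp}{\iu z}\|_{L^2(\T)}=O(\eps)\quad\text{for each }z\in\cZ .
\end{equation}
Moreover $\|w^\sharp\|\le C$ and, by \eqref{symm}, $\|\tilde Lw^\sharp\|\le C\eps^3$.

\emph{Step 2: internal modes.}
The Fourier coefficients of $w^\sharp$ satisfy
\begin{equation}\label{modes}
(\cL+\eps\omega k\Sigma)\hat w^\sharp_k=\big(\tilde Lw^\sharp-Bw^\sharp\big)^\wedge_k .
\end{equation}
Let $\phi$ be an internal mode of frequency $\nu$, and pair \eqref{modes} with $\phi^\eps$. By Lemma~\ref{lem:cut} and \eqref{B}, the sequence $(\eps\omega k-\nu)(\hat w_k^\sharp,\Sigma\phi^\eps)$ is $o(\eps)$ in $\ell^2(\mathbb Z)$. Fix $\delta'>0$ and suppose that
\begin{equation}\label{nonres}
\operatorname{dist}\big(\nu/(\eps\omega),\mathbb Z\big)\ge\delta' .
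\end{equation}
Since $\phi^\eps\to\phi$ in $L^2$, we conclude that
\begin{equation}\label{internal}
\sum_k|(\hat w_k^\sharp,\Sigma\phi)|^2=o(1).
\end{equation}
For $\eps\le|\nu|$, condition \eqref{nonres} fails on a set of $\omega$ of measure at most $C\delta'$.

\emph{Step 3: conclusion.}
Let $\delta>0$, take $n$ from Lemma~\ref{lem:local}, and impose \eqref{nonres} for the internal modes among $\phi_1,\dots,\phi_n$. Apply the lemma to each $\hat w^\sharp_k$, with $\nu=\eps\omega k$, and take the $\ell^2$ norm in $k$. By \eqref{B}, \eqref{sharp}, \eqref{modes} and \eqref{internal},
\[
\|\jp y^{-1}w^\sharp\|\le C\delta+o(1),
\]
with $C$ independent of $\delta$ and $\delta'$. Pairing $w^\sharp$ with $Z_1,Z_2$ and using $\ddotp w{Z_j}=O(\eps^3)$, we get the same bound for $t_1$ and $t_2$, and therefore for $\|\jp y^{-1}w\|$.

We have $|\partial_\mu[U(u_0)]|\le C\jp y^{-2}+o(1)$, where $y=x-q/\eps$. So if we fix $\delta$ small enough, \eqref{G} holds for small $\eps$. The excluded $\omega$ have measure at most $Cn\delta'$. Since $\delta'$ is arbitrary and $n$ does not depend on it, the proposition follows.
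\end{proof}

\section{Lower bound on the eigenvalues}\label{sec:L2}

In this section we bound the inverse of the truncated linearized operator in $L^2$. We first fix exponents that depend only on $d,r,r_0$. Let $\beta=1/(6r+6)$, and choose integers
\begin{equation}\label{exponents}
\tau\ge2d+\frac d{r_0}+4,\qquad K\ge\frac{96}\beta(2\tau+4),\qquad s_1=K+1,\qquad \sigma=3\tau+m+6 .
\end{equation}
We consider scales $N\ge\eps^{-A}$ and set
\[
\ell:=N^{\beta/48}.
\]
The notation $X\lessapprox Y$ means $X\le C\eps^{-c}(\log N)^cY$, with $c$ depending only on $d,r,r_0$. Finitely many such exponents $c$ occur below. We choose the integer $A\ge10$ so large that, for each of them, and for $c=s_1$,
\begin{equation}\label{absorb}
C\eps^{-c}(\log N)^c\le\ell^{1/2}
\end{equation}
when $\eps$ is small. The constants $C$ may depend on $M$, but $A$ \emph{does not}.

By the Golden--Thompson inequality \cite{Si},
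\[
\operatorname{tr}e^{-H/N}\le CN^{d/2}\int e^{-V/N}dx\le C\eps^{-d}N^{d/2+d/r_0}.
\]
Thus, for any fixed $C_1$,
\begin{equation}\label{count}
H\text{ has at most }N^{\tau-4}\text{ eigenvalues below }C_1N .
\end{equation}

We call a family $u\in C^2(\Xi,\Pi_NX^0)$ \emph{admissible at scale $N$} if
\begin{equation}\label{adm}
\|u-u_0\|_{s_1}+\|\partial_\xi(u-u_0)\|_1\le\eps^5\quad\text{on }\Xi .
\end{equation}
In this section and the next two, $u$ is such a family, $U=U(u)$, and $L_N=\Pi_NL(u)\Pi_N$ acts on the range of $\Pi_N$. By \eqref{apbounds} and Appendix~\ref{app:spaces},
\begin{equation}\label{Ubounds}
\sup_\theta\|U\|_\cB\le C,\qquad
\|U\|_{s_1}+\|\partial_\xi U\|_1+\|\chi^{-2}U\|_{L^\infty}+\|\chi^{-2}\partial_\xi U\|_{L^\infty}\lessapprox1 .
\end{equation}

\begin{proposition}\label{prop:L2}
For all $\xi\in\cG$ outside a set of measure at most $N^{-1}$, we have $\|L_N^{-1}\|\le N^\tau$.
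\end{proposition}

\begin{proof}
Fix $\omega$, and divide $I$ into $O(\eps^{-4})$ intervals of length at most $\eps^4$. We need only consider an interval $I'$ containing a point $\mu_0$ with $(\omega,\mu_0)\in\cG$. We claim that, for $\mu\in I'$,
\begin{equation}\label{mono}
L_Nv=ev,\quad \|v\|=1,\quad |e|\le\eps^4\qquad\Longrightarrow\qquad \ddotp{(\partial_\mu L_N)v}v\ge\tfrac12 .
\end{equation}

For $|k|\le N$, the vectors $(H+\lambda+\eps\omega k\Sigma)\hat v_k$ are the Fourier coefficients of $(e-U-P)v$, which is bounded in $L^2$. The smoothing estimate \eqref{smooth} therefore gives $\|\chi(1-\Pi_{N/2})v\|\le C(\eps N)^{-\beta}$. By \eqref{Ubounds},
\[
\|(1-\Pi_N)Uv\|\le\|U(1-\Pi_{N/2})v\|+\sum_{|j|>N/2}\|\hat U_j\|_{L^\infty}\lessapprox N^{-\beta}.
\]
Hence $\|L(u)v\|\le2\eps^4$, by \eqref{absorb}.

By \eqref{apbounds} and \eqref{adm}, the operator $L(u)$ at $\mu$ differs from $L(u_0)$ at $\mu_0$ by $O(\eps^4)$ in norm. The same is true of $\partial_\mu U$ and of $z_1,z_2$. So we may apply \eqref{G} and \eqref{vz} at $\mu_0$, and we find
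\[
\ddotp{(\partial_\mu L_N)v}v=\partial_\mu\lambda+\ddotp{(\partial_\mu U)v}v+2\sum_j\ddotp v{z_j}\ddotp v{\partial_\mu z_j}\ge\tfrac34-C\eps^2 .
\]
This proves \eqref{mono}.

The operator $L_N$ is $H$ plus a bounded symmetric operator that is $C^2$ in $\mu$. Its eigenvalues $e_i(\mu)$, in increasing order, are Lipschitz functions. For almost every $\mu$, we have $e_i'=\ddotp{(\partial_\mu L_N)v}v$ for some normalized eigenvector $v$ belonging to $e_i$; see \cite{Ka}. By \eqref{mono}, the set $\{\mu\in I':|e_i|\le N^{-\tau}\}$ is then an interval of length at most $4N^{-\tau}$. Since $L_N\ge H-CN$, estimate \eqref{count} shows that this set is nonempty for at most $CN^{\tau-3}$ indices $i$. The total excluded measure is at most $C\eps^{-4}N^{-3}\le N^{-1}$.
\end{proof}

\section{Barriers at high frequencies}\label{sec:barrier}

In this section we find frequencies across which $L_N$ transmits almost nothing. Let $L_N^\flat$ be $L_N$ with $U$ replaced by $\Pi_\ell U$, so that the potential couples only frequencies at distance at most $\ell$. We call a positive integer $b$ a \emph{barrier} if, whenever $L_N^\flat v=h$ and $\big||k|-b\big|\le\ell$,
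\begin{equation}\label{barrier}
\|\hat v_k\|\le2N^\tau\max_{k'}\|\hat h_{k'}\|+N^{-\tau-3}\max_{k'}\|\hat v_{k'}\|,
\end{equation}
where the maxima are over $|k'-k|\le(K+1)\ell$.

\begin{proposition}\label{prop:barrier}
For all $\xi\in\Xi$ outside a set of measure at most $\ell^{-1/2}$, and for every power of two $Q\in[N^{1/4},N/4]$, there is a barrier $b_Q\in[Q,2Q)$.
\end{proposition}

We need some preparation. Divide $\Xi$ into $O(\ell^{12})$ rectangles with sides comparable to $\ell^{-6}$. On each rectangle we choose a fixed reference operator $H_*$, as follows.

In cases (A) and (C), let $U^*$ be the value of $U$ at the center of the rectangle. By \eqref{fprime}, its two diagonal entries are equal to one real function $\mathsf d(\theta,x)$. We set $H_*=H+\hat{\mathsf d}_0$. In case (B) we set $H_*=H-W_1(\eps x)$. In all cases $H_*-H$ is a uniformly bounded real function, so \eqref{smooth} applies to $H_*$. Define
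\[
D_k=H_*+\lambda+\eps\omega k\Sigma,\qquad \tilde U_j=\hat U_j+\delta_{j0}(H-H_*).
\]
Then $|\tilde U_j|\le C$ and $|\tilde U_j|\lessapprox\chi^2$.

Since $\partial_\mu\lambda\ge\frac12$, estimate \eqref{count} shows that
\begin{equation}\label{Dinv}
\|D_k^{-1}\|\le N^\tau\quad\text{for all }|k|\le N
\end{equation}
holds on a set $\Xi'$ with $|\Xi\setminus\Xi'|\le C\ell^6N^{-3}\le N^{-1}$.

Fix $Q$, and let $\cK=\{k:Q/2\le|k|\le3Q\}$. For $\xi\in\Xi'$ and $k,k'\in\cK$ put
\[
T_{kk'}=|D_k|^{-1/2}\,\tilde U_{k-k'}\,|D_{k'}|^{-1/2}.
\]
We call $k\in\cK$ \emph{regular} if $\|T_{kk'}\|\le\ell^{-2}$ for all $k'\in\cK$ with $|k-k'|\le\ell$. Let $n_Q(\xi)$ be the number of $k\in\cK$ that are not regular.

\begin{lemma}\label{lem:few}
$\displaystyle\int_{\Xi'}n_Q\,d\xi\lessapprox Q\ell^{-2}$.
\end{lemma}

\begin{proof}
For $k\in\cK$, the numbers $|\lambda\pm\eps\omega k|$ are comparable to $\eps Q$, which is large. Since $Q^{-\beta}\le\ell^{-12}$, estimate \eqref{smooth} gives
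\begin{equation}\label{far}
\|\chi\jp{D_k}^{-1/2}\|^2=\|\chi\jp{D_k}^{-1}\chi\|\lessapprox\ell^{-12}.
\end{equation}

\emph{Case (B).} The spectrum of $H_*$ lies in an arithmetic progression whose step is comparable to $\eps$. So, for each $k$, the set where $\|D_k^{-1}\|>\ell^3$ has measure $\lessapprox\ell^{-3}$. Off this set, \eqref{far} gives $\|\chi|D_k|^{-1/2}\|^2\lessapprox\ell^{-9}$. Thus a given $k$ is regular except on a union of at most $2\ell+1$ such sets, and the lemma follows.

\emph{Cases (A) and (C).} Let $E_i$ and $\varphi_i$ be the eigenvalues and orthonormal eigenfunctions of the scalar operator $H_*$. We first show that
\begin{equation}\label{Weyl}
\sum_{E_i\le Q}\|\chi\varphi_i\|^2\le CQ .
\end{equation}
The kernel of $e^{-H_*/Q}$ is at most $CQ^{d/2}e^{-Q|x-\tilde x|^2/4}$. In case (A) this gives $\sum_{E_i\le Q}|\varphi_i(x)|^2\le CQ$, and \eqref{Weyl} follows. In case (C) only invariant eigenfunctions occur, so we average the kernel over $\tilde x=Ox$, $O\in\mathrm O(d-1)$. The result is at most $CQ^{d/2}(Q^{1/2}|x'|)^{2-d}=CQ|x'|^{2-d}$. Since $\chi^2|x'|^{2-d}$ is integrable, \eqref{Weyl} follows again.

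Let $\Theta(x)=1/|x|$ for $N^{-\tau}\le|x|\le1$, and $\Theta(x)=0$ otherwise. Then $\int\Theta\le C\log N$. On $\Xi'$ we can write
\[
|D_k|^{-1/2}=\Theta(D_k)^{1/2}+\mathsf f_k,\qquad \|\chi\mathsf f_k\|\lessapprox\ell^{-6},
\]
by \eqref{far}. One diagonal entry of $D_k$ is larger than $1$; which one depends only on the sign of $k$. The other is $H_*+e_k$, where
\[
e_k:=\lambda-\eps\omega|k| .
\]
So $\Theta(D_k)$ acts on a single component, and only a diagonal entry of $\tilde U_{k-k'}$ appears between $\Theta(D_k)^{1/2}$ and $\Theta(D_{k'})^{1/2}$. By \eqref{Ubounds}, $|U-U^*|\lessapprox\ell^{-6}\chi^2$ on the rectangle. If $U$ is replaced by $U^*$, that diagonal entry becomes $\hat{\mathsf d}_{k-k'}$ for $k\ne k'$, and it becomes \emph{zero} for $k=k'$, by the choice of $H_*$. Bounding operator norms by Hilbert--Schmidt norms, we obtain, for $|k-k'|\le\ell$,
\begin{equation}\label{Tbound}
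\|T_{kk'}\|\lessapprox\ell^{-6}(1+t_k+t_{k'})+x_{kk'}^{1/2}.
\end{equation}
Here $x_{kk}=0$, and
\begin{align*}
t_k&=\sum_i\|\chi\varphi_i\|^2\,\Theta(E_i+e_k),\\
x_{kk'}&=\sum_{i,j}|(\hat{\mathsf d}_{k-k'}\varphi_j,\varphi_i)|^2\,\Theta(E_i+e_k)\,\Theta(E_j+e_{k'})\qquad(k\ne k').
\end{align*}
Only terms with $c\eps Q\le E_i\le Q$ and $|E_i-E_j|\le\ell$ can be nonzero. We now average $t_k$ and $x_{kk'}$ over a rectangle $\square$.

Consider $t_k$ first. Since $-\partial_\omega e_k$ is comparable to $\eps Q$, we have
\[
\int_\square\Theta(E_i+e_k)\,d\xi\lessapprox\ell^{-6}Q^{-1}.
\]
On $\square$ the function $e_k$ varies by at most $C\eps Q\ell^{-6}$, and consecutive $e_k$ differ by $\eps\omega$. Hence, for given $i$, the number of $k$ for which this integral is nonzero is $\lessapprox Q\ell^{-6}$. Summing over $k$, over $i$ by means of \eqref{Weyl}, and over the rectangles, we get
\begin{equation}\label{tavg}
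\int_\Xi\sum_{k\in\cK}t_k\,d\xi\lessapprox Q .
\end{equation}

For $x_{kk'}$ we need both parameters. Fix the sign of $k$ and the difference $n=|k'|-|k|$, where $0<|n|\le\ell$. Then $e_{k'}=e_k-\eps\omega n$. For fixed $\omega$, the maps $\mu\mapsto e_k$ have derivative at least $\frac12$, and their ranges cover any point at most $C/\eps$ times. Therefore
\begin{multline*}
\sum_k\int_\square\Theta(E_i+e_k)\Theta(E_j+e_{k'})\,d\xi\\
\le\frac C\eps\iint_{\R^2}\Theta(E_i+e)\,\Theta(E_j+e-\eps\omega n)\,d\omega\,de\lessapprox1 .
\end{multline*}
Furthermore, by \eqref{smooth} and \eqref{Ubounds},
\begin{align*}
\sum_{j:\,|E_j-E_i|\le\ell}|(\hat{\mathsf d}_{\pm n}\varphi_j,\varphi_i)|^2
&\le C\ell^2\|\jp{H_*-E_i}^{-1}\chi\|^2\,\|\chi^{-2}\mathsf d\|_{L^\infty}^2\|\chi\varphi_i\|^2\\
&\lessapprox\ell^{-22}\|\chi\varphi_i\|^2 .
\end{align*}
We sum over $i$ by means of \eqref{Weyl}, over the $O(\ell)$ values of $n$, and over the $O(\ell^{12})$ rectangles. This gives
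\begin{equation}\label{xavg}
\int_\Xi\sum_{|k-k'|\le\ell}x_{kk'}\,d\xi\lessapprox Q\ell^{-9}.
\end{equation}

By \eqref{Tbound} and \eqref{absorb}, $k$ is regular if $t_{k'}\le\ell^3$ and $x_{kk'}\le\ell^{-6}$ for all $k'\in\cK$ within distance $\ell$ of $k$. Thus
\[
n_Q\le3\ell\cdot\ell^{-3}\sum_kt_k+\ell^6\sum_{|k-k'|\le\ell}x_{kk'},
\]
and the lemma follows from \eqref{tavg} and \eqref{xavg}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:barrier}]
Let $\xi\in\Xi'$ and $b\in[Q,2Q)$, and suppose that all integers within distance $K\ell$ of $\pm b$ are regular. We show that $b$ is a barrier.

All frequencies involved lie in $\cK$. The operator $P$ does not act on them, because $Q/2>\eps^{-2}$. So the equation $L_N^\flat v=h$ reads
\[
D_k\hat v_k+\sum_{|k'-k|\le\ell}\tilde U_{k-k'}\hat v_{k'}=\hat h_k .
\]
Put $y_k=\||D_k|^{1/2}\hat v_k\|$. At a regular $k$, the equation and \eqref{Dinv} give
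\[
y_k\le N^{\tau/2}\|\hat h_k\|+3\ell^{-1}\max_{|k'-k|\le\ell}y_{k'} .
\]
Whether or not $k$ is regular, they give
\[
y_k\le N^{\tau/2}\Big(\|\hat h_k\|+C\ell\max_{|k'-k|\le\ell}\|\hat v_{k'}\|\Big).
\]
Apply the first inequality $K$ times and then the second once. Since $\|\hat v_k\|\le N^{\tau/2}y_k$ and $(3/\ell)^K\le\ell^{-K/2}\le N^{-2\tau-4}$, we obtain \eqref{barrier}.

Consequently, if $[Q,2Q)$ contains no barrier, then $n_Q\ge Q/(CK\ell)$. By Lemma~\ref{lem:few} and Chebyshev's inequality, this happens on a set of measure $\lessapprox\ell^{-1}$. We sum over the $O(\log N)$ values of $Q$, add $|\Xi\setminus\Xi'|$, and use \eqref{absorb}.
\end{proof}

\section{Tame bound on the inverse}\label{sec:tame}

In this section we combine the $L^2$ bound with the barriers. We say that $\xi$ is \emph{good} if $\|L_N^{-1}\|\le N^\tau$ and the barriers $b_Q$ of Proposition~\ref{prop:barrier} all exist.

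\begin{proposition}\label{prop:tame}
Fix an integer $s\ge1$, and let $Y=N^{s/4}+\sup_\Xi\|u\|_s$. Let $\xi_0$ be good, and let $\xi\in\Xi$ satisfy $|\xi-\xi_0|\le N^{-\sigma}$. If $\eps$ is small, depending on $s$, then $L_N=L_N(\xi)$ is invertible, and
\[
\|L_N^{-1}h\|_0\le N^\sigma\|h\|_0,\qquad \|L_N^{-1}h\|_s\le N^\sigma\big(\|h\|_s+Y\|h\|_0\big)
\]
for $h\in\Pi_NX^0$. Moreover $HL_N^{-1}h\in X^0$.
\end{proposition}

\begin{proof}
\emph{Step 1: a weighted estimate at $\xi_0$.}
Let $\mathsf w$ be the Fourier multiplier
\[
\mathsf w(k)=N^{s/4}\,2^{s\,\#\{Q:\ b_Q\le|k|\}} .
\]
For $|k|\le N$ it is comparable to $(N^{1/4}+|k|)^s$. It jumps only at the barriers. It is constant for $|k|<N^{1/4}$, and so it commutes with $P$.

Let $L^\flat=L_N^\flat(\xi_0)$. The commutator $[L^\flat,\mathsf w]v$ involves only those $\hat v_k$ for which $|k|$ is within distance $\ell$ of some $b_Q$. There are $O(\ell\log N)$ of them, and \eqref{barrier} applies to each. The weight changes by a bounded factor over a distance $(K+2)\ell$. Hence
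\[
\|[L^\flat,\mathsf w]v\|\le C\ell^2\log N\,\big(N^\tau\|\mathsf wL^\flat v\|+N^{-\tau-3}\|\mathsf wv\|\big).
\]
Insert this into $\|\mathsf wv\|\le N^\tau\|L^\flat\mathsf wv\|$ and absorb the last term. The result is
\begin{equation}\label{weighted}
\|\mathsf wv\|\le N^{2\tau+2}\|\mathsf wL^\flat v\| .
\end{equation}

\emph{Step 2: perturbation.}
The difference $\mathcal E=L_N(\xi)-L^\flat$ has two parts. The first comes from $\eps\omega\partial_\theta$, $\lambda$ and $P$. It commutes with $\mathsf w$ and has norm at most $CN^{1-\sigma}$. The second is $\Pi_NU_1\Pi_N$, where $U_1=U(\xi)-\Pi_\ell U(\xi_0)$. By \eqref{Ubounds},
\[
\|U_1\|_1\lessapprox N^{-\sigma}+\ell^{1-s_1},\qquad \|U_1\|_s\le CY .
\]
By \eqref{exponents}, both $\|\mathcal E\|$ and $\|U_1\|_1$ are at most $N^{-2\tau-4}$. Thus $\|L_N^{-1}\|\le2N^\tau$.

Since $\mathsf w(k)\le C\mathsf w(k')+C|k-k'|^s$, Young's inequality gives
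\[
\|\mathsf w\mathcal Ev\|\le CN^{-2\tau-4}\|\mathsf wv\|+CYN\|v\| .
\]
Let $L_Nv=h$. We apply \eqref{weighted} with $L^\flat v=h-\mathcal Ev$ and obtain
\begin{equation}\label{low}
\|v\|_{0,0}\le2N^\tau\|h\|_0,\qquad \|v\|_{s,0}\le CN^{3\tau+3}\big(\|h\|_s+Y\|h\|_0\big).
\end{equation}

\emph{Step 3: regularity in $x$.}
We have $Hv=h+\iu\eps\omega\partial_\theta v-\lambda v-\Pi_NUv-Pv$, and $\|z_j\|_s\le C\eps^{-s}\le Y$. So \eqref{product} gives, for $0\le j\le m$,
\begin{align*}
\|v\|_{0,j+1}&\le\|h\|_0+CN\|v\|_{0,j},\\
\|v\|_{s,j+1}&\le\|h\|_s+CN\big(\|v\|_{s,j}+Y\|v\|_{0,j}\big).
\end{align*}
Starting from \eqref{low}, $m$ steps cost a factor $CN^m$ and yield the two estimates. One more step gives the last assertion.
\end{proof}

\section{Proof of Theorem~\ref{thm}}\label{sec:proof}

We fix the remaining exponents,
\[
\kappa=6\sigma+10,\qquad \varrho=2\kappa+s_1,\qquad S=8\varrho,\qquad M=A\varrho+2,
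\]
and take $\eps$ small last. Let $N_0=\eps^{-A}$ and $N_{n+1}=N_n^{3/2}$. Starting from $u_0$, $\cG_{-1}=\cG$ and $\zeta_{-1}=1$, we construct families $u_n$, decreasing measurable sets $\cG_n$ and cutoff functions $\zeta_n$ on $\Xi$ such that:
\begin{itemize}
\item[(i)] $u_n$ is admissible at scale $N_n$, and $Hu_n\in X^0$;
\item[(ii)] $\|u_n\|_S\le N_n^{S/2}$ and $\|\partial_\xi^2u_n\|_1\le N_n^\kappa$ on $\Xi$;
\item[(iii)] $\|\Phi(u_n)\|_0\le N_n^{-\varrho}$ wherever $\zeta_{n-1}=1$.
\end{itemize}
For $n=0$ these statements follow from \eqref{apbounds} and \eqref{res0}. Assume them up to the index $n$, and write $N=N_n$.

\emph{The Newton step.}
We apply Propositions~\ref{prop:L2} and~\ref{prop:barrier} to $u_n$. They give a set $\cG_n\subset\cG_{n-1}$ of good parameters with
\begin{equation}\label{loss}
|\cG_{n-1}\setminus\cG_n|\le2N_n^{-\beta/96}.
\end{equation}
Choose a smooth $\zeta_n:\Xi\to[0,1]$ that equals $1$ within distance $N^{-\sigma}/4$ of $\cG_n$, vanishes beyond distance $N^{-\sigma}/2$, and satisfies $|\partial_\xi^j\zeta_n|\le CN^{j\sigma}$ for $j\le2$. On the support of $\zeta_n$ we have $\zeta_{n-1}=1$, and Proposition~\ref{prop:tame} applies with $s=S$. Set $u_{n+1}=u_n+v_n$, where
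\begin{equation}\label{step}
v_n=-\zeta_nL_N^{-1}\Pi_N\Phi(u_n)=-\zeta_n\big(u_n+L_N^{-1}\Pi_Nh_n\big)
\end{equation}
and $h_n=f'(u_n)u_n-f(u_n)-Pu_0$. By (iii) and the first formula in \eqref{step},
\begin{equation}\label{vsmall}
\|v_n\|_0\le N^{\sigma-\varrho}\quad\text{on }\Xi .
\end{equation}

\emph{Proof of (ii).}
We have $\|h_n\|_0\le C$ and $\|h_n\|_S\le CN^{S/2}$. The second formula in \eqref{step} and the tame bound give
\[
\|u_{n+1}\|_S\le CN^{\sigma+S/2}\le N^{3S/4}=N_{n+1}^{S/2}.
\]
The first and second $\xi$-derivatives of $L_N$ are bounded operators on $\Pi_NX^0$, of norm at most $CN$ and $CN^\kappa$ respectively. The same bounds hold in $X^0$ for the derivatives of $h_n$ and $u_n$. Differentiating the second formula in \eqref{step} twice, we find
\begin{equation}\label{second}
\|\partial_\xi^2v_n\|_1\le N^{3\sigma+4+\kappa}=N^{3\kappa/2-1}.
\end{equation}
This proves (ii) for $n+1$.

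\emph{Proof of (i).}
By \eqref{vsmall}, $\|v_n\|_{s_1}\le N^{-2}$. Interpolation between \eqref{vsmall} and \eqref{second} on the rectangle $\Xi$ gives
\[
\|\partial_\xi v_n\|_1^2\le CN^{\sigma+1-\varrho}N^{3\kappa/2}\le N^{-4}.
\]
Since $2\sum_jN_j^{-2}\le\eps^5$, the family $u_{n+1}$ satisfies \eqref{adm}. Also $Hv_n\in X^0$, by Proposition~\ref{prop:tame}.

\emph{Proof of (iii).}
Where $\zeta_n=1$, we have
\[
\Phi(u_{n+1})=-\Pi_N\big(f(u_n+v_n)-f(u_n)-f'(u_n)v_n\big)-(1-\Pi_N)f(u_{n+1}).
\]
Since $\varrho>4\sigma+4$, it follows that
\[
\|\Phi(u_{n+1})\|_0\le C\|v_n\|_1^2+CN^{-S}\|u_{n+1}\|_S\le CN^{2\sigma+2-2\varrho}+CN^{-2\varrho}\le N_{n+1}^{-\varrho}.
\]
The induction is complete.

\emph{The limit.}
Let $\Xi_\eps=\bigcap_n\cG_n$. By Proposition~\ref{prop:G} and \eqref{loss}, $|\Xi\setminus\Xi_\eps|\to0$. For $\xi\in\Xi_\eps$, the sequence $u_n$ converges in $X^{s_1}\subset C^1(\T,\cB)$ to a function $u$ with
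\[
\Phi(u)=0,\qquad \|u-u_0\|_{s_1}\le\eps^5 .
\]
Thus $F(u)=c_1z_1+c_2z_2$ for some real $c_1,c_2$. By \eqref{Noether}, $F(u)$ is orthogonal to $\iu u=z_1+O(\eps^5)$ and to $\eps\partial_\theta u=z_2+O(\eps^5)$. The Gram matrix of $z_1,z_2$ is uniformly invertible, so $c_1=c_2=0$. Hence $F(u)=0$, and $\psi(t)=e^{\iu\lambda t}u(\eps\omega t)$ solves \eqref{NLS}.

Finally, with all functions evaluated at $\theta=\eps\omega t$, let $p$ be as in \eqref{frame} and set
\[
a=q/\eps,\qquad \gamma=\lambda t+\Gamma/\eps,\qquad w=\Psi-\eta_\mu+\cS^{-1}(u-\uap).
\]
The operators $\cS^{-1}$ are uniformly bounded in the norm $\|\cdot\|_{\mathcal H}$, because $q$, $p$ and $\nabla\log W$ are bounded. So \eqref{T1} and \eqref{T2} follow from \eqref{ansatz}. The equations \eqref{T3} follow from \eqref{frame}, \eqref{ansatz} and \eqref{orbit}.\qed

\begin{proof}[Proof of Corollary~\ref{cor}]
The map $(\theta,\omega,\mu)\mapsto(q_\omega(\theta),p_\omega(\theta),\mu)$ is a Lipschitz map from $\T\times\Xi$ onto $\mathcal A\times I\subset\R^3$. The image of $\T\times(\Xi\setminus\Xi_\eps)$ therefore has measure $o(1)$. For any point outside this image, we take the appropriate time translate of the solution in Theorem~\ref{thm} and use \eqref{T1} and \eqref{T2}.
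\end{proof}

\appendix

\section{Bounds in the spaces $X^s$}\label{app:spaces}

In this appendix we collect standard estimates and check that they are uniform in $0<\eps\le1$. The reason is that $V\ge1$ and $|\partial^\alpha V|\le C_\alpha V$ hold uniformly. For integers $j\ge0$,
\begin{equation}\label{equiv}
\|H^ju\|\simeq[u]_{2j}\simeq\|u\|_{\Sob^{2j}}+\|V^ju\|,\qquad
[u]_n:=\sum_{|\alpha|\le n}\|V^{(n-|\alpha|)/2}\partial^\alpha u\| .
\end{equation}
For fixed $\eps$ this is the usual description of $D(H^j)$; cf.\ \cite{BCM}. To check the constants, let $u$ be a Schwartz function.

Let $T=V^{(n-|\alpha|)/2}\partial^\alpha$, where $n\ge1$ and $|\alpha|\le n$. Then $\|[H,T]u\|\le C[u]_{n+1}$, and hence
\[
[Tu]_1^2\le C\dotp{HTu}{Tu}\le C\big([Hu]_{n-1}+[u]_n\big)[u]_{n+1}.
\]
Summing over $T$ gives $[u]_{n+1}\le C([Hu]_{n-1}+[u]_n)$. By induction, $[u]_n\le C\|H^{n/2}u\|$. The converse follows from Leibniz' rule.

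For the second equivalence, let $a_i$ be the sum of the terms of $[u]_n$ with $|\alpha|=i$. Integration by parts gives $a_i^2\le Ca_{i-1}(a_{i+1}+a_i)$ for $0<i<n$, and therefore $a_i\le C(a_0+a_n)$.

By \eqref{equiv}, Sobolev's inequality and the bound $\jp x\le C\eps^{-1}V^{1/r_0}$,
\[
\|u\|_{L^\infty}+\eps^{2d}\|\chi^{-2}u\|_{L^\infty}\le C\|u\|_\cB,\qquad
\|H^j(uv)\|\le C\|u\|_\cB\|H^jv\|\quad(0\le j\le m).
\]
Since $\sum_k\|\hat u_k\|_\cB\le C\|u\|_1$, Young's inequality gives
\begin{equation}\label{product}
\|uv\|_{s,j}\le C_s\big(\|u\|_1\|v\|_{s,j}+\|u\|_s\|v\|_{1,j}\big),\qquad 0\le j\le m .
\end{equation}

Let $G$ be a smooth function on $\mathbb C=\R^2$ with $G(0)=0$. By \eqref{equiv}, the map $u\mapsto G(u)$ is smooth on $\cB$, and its derivatives are bounded on bounded sets, uniformly in $\eps$. The chain rule and the Gagliardo--Nirenberg inequality in $\theta$ then give, for integers $s\ge0$,
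\[
\|G(u)\|_s\le C_s\|u\|_s,\qquad \|G(u+v)-G(u)-G'(u)v\|_0\le C\|v\|_1^2,
\]
as long as $\sup_\theta(\|u\|_\cB+\|v\|_\cB)$ stays bounded.

\section{A local smoothing estimate}

In this appendix we quantify the fact that a wave of high energy has little mass in a bounded region. The argument uses a trace estimate of Agmon--H\"ormander type \cite{AH}.

\begin{lemma}
For $R\ge1$, real $e$ with $|e|\ge1$, and $v\in\Sob^2$,
\begin{equation}\label{shell}
\|\jp x^{-1}v\|\le CR^{-1/3}\|v\|+CR^{2/3}|e|^{-1/2}\|(-\Delta-e)v\|_{L^2(B_{2R})} .
\end{equation}
If $H_*-H$ is a real function bounded by a fixed constant, then for all real $e$,
\begin{equation}\label{smooth}
\|\chi\jp{H_*-e}^{-1}\|\le C\jp e^{-\beta},\qquad \beta=\frac1{6r+6}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\vartheta_R=\vartheta(\cdot/R)$ and $\tilde v=\vartheta_Rv$. Then $\|\jp x^{-1}(v-\tilde v)\|\le R^{-1}\|v\|$, and
\[
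(-\Delta-e)\tilde v=\vartheta_R(-\Delta-e)v+(\Delta\vartheta_R)v-2\nabla\cdot(v\nabla\vartheta_R).
\]
Let $\zeta$ be the variable dual to $x$, and put $\delta=R^{-2/3}$. We split $\tilde v$ according to whether $\zeta$ lies in the shell $\big||\zeta|-|e|^{1/2}\big|\le\delta$.

Off the shell, $\big||\zeta|^2-e\big|\ge\delta(|\zeta|+|e|^{1/2})$. So this part of $\tilde v$ has norm at most
\[
\delta^{-1}|e|^{-1/2}\|(-\Delta-e)v\|_{L^2(B_{2R})}+C\delta^{-1}R^{-1}\|v\| .
\]

Divide the shell into $d$ pieces, on the $j$th of which $|\zeta_j|\ge|\zeta|/\sqrt d$. Every line parallel to the $j$th axis meets the $j$th piece in a set of measure at most $C\delta$. By the Cauchy--Schwarz inequality in $\zeta_j$, the corresponding part of $\tilde v$ has $L^2$ norm at most $C\delta^{1/2}\|v\|$ on every hyperplane $x_j=\text{const}$. We square, multiply by $\jp{x_j}^{-2}$ and integrate in $x_j$. This proves \eqref{shell}.

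For \eqref{smooth} we may assume $|e|\ge1$. By \eqref{W},
\[
\|(-\Delta-e)v\|_{L^2(B_{2R})}\le\|(H_*-e)v\|+CR^r\|v\| .
\]
Taking $R=|e|^{1/(2r+2)}$ in \eqref{shell}, we get $\|\chi v\|\le C|e|^{-\beta}\big(\|v\|+\|(H_*-e)v\|\big)$, which is \eqref{smooth}.
\end{proof}

\end{document}
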